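\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\diag}{\operatorname{diag}}

\title{Nonlinear optimization over totally unimodular systems\\
and strictly $\Delta$-modular integer programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider objectives $f(c^\top x,Wx)$ on the integer points of a polyhedron with a
totally unimodular constraint matrix. The cost vector $c$ is binary encoded, $W$ has a
fixed number of rows, and $f$ is non-decreasing in its first argument. This is NP-hard
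for general $f$. When $f$ is periodic in $Wx$, it contains integer programming with a
strictly $\Delta$-modular matrix, a central case of the conjecture that bounded
subdeterminants make integer programming tractable. Polynomial-time optimization for
that case has been known only for $\Delta\le2$.

We give randomized polynomial-time algorithms for the following problems.

1- Minimizing $c^\top x$ over the integer points of a totally unimodular system at which
a given polynomial of fixed degree is nonzero modulo a prime.

2- Minimizing $f(c^\top x,Wx)$ over such a system when the period of $f$ is a fixed prime
power. The rows of $W$ may be replaced by polynomials of fixed degree.

3- Strictly $\Delta$-modular integer programming, with an arbitrary linear objective, for
every fixed prime power $\Delta$.

The algebraic ingredient is an algorithm for a minimum-cost common base of two
vectorial matroids, with binary-encoded costs, subject to a polynomial side condition.
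\end{abstract}

\section*{Introduction}

Our subject is the nonlinear discrete optimization problem
\[
\tag*{$P(\calF,c,f,W)$:}
\min\left\{f(c^\top x,\,Wx)\ :\ x\in\calF\right\},
\]
where $\calF\subseteq\Z^n$, the vector $c\in\Z^n$ is binary encoded, $W\in\Z^{d\times n}$,
and $f$ is given by a comparison oracle and is non-decreasing in its first argument.

Berstein, Lee, Onn and Weismantel \cite{BLOW} asked how much of linear combinatorial
optimization survives the passage to a nonlinear function of $Wx$. For general sets
$\calF$ with a separation oracle, they needed $f$ to have a convexity or concavity
property. For arbitrary $f$, they treated common bases of two vectorial matroids. In both
settings, a binary-encoded $c$ enters only as a primary objective, which is optimized
before $f$ is consulted.

Here $c$ competes with the nonlinear part, and
\[
\calF=\left\{x\in\Z^n\ :\ Ux=b,\ \ \underline x\le x\le\overline x\right\},
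\]
where $U$ is totally unimodular and the data are integral (bounds may be infinite).
Inequalities are covered by slack variables. Some restriction on $f$ is necessary.
Indeed, for a graph, the $0/1$ system $y_e\le x_v$ ($v\in e$) is totally unimodular, and
$(\sum x_v,\sum y_e)$ takes the value $(k,\binom k2)$ exactly when there is a $k$-clique.
We assume that $f$ is \emph{periodic}, that is, it depends on $Wx$ only modulo a fixed
integer $q$.

This case matters because of a well-known conjecture: integer programs whose matrix has
full column rank and maximal minors bounded by a constant should be solvable in polynomial
time (see \cite{AWZ,FJWY}, and \cite{NNZ} for a recent account). A matrix of full column
rank is \emph{strictly $\Delta$-modular} if all of its maximal minors lie in
$\{0,\pm\Delta\}$. The corresponding integer programs are totally unimodular systems with
added congruences, and the algorithm for $\Delta=2$ in \cite{AWZ} works by reduction to
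this form.

Our results are as follows. All of the algorithms are randomized and may err, with a
probability that can be made exponentially small.

\begin{enumerate}
\item[] ({\bf Theorem \ref{thm_tu}}) \emph{Given a prime $p$ and an integer-valued
polynomial $\varphi$ of fixed degree, we can minimize $c^\top x$ over
$\{x\in\calF:\varphi(x)\not\equiv0\pmod p\}$ in polynomial time.}
\begin{itemize}
\item[$\bullet$] For $p=2$ and linear $\varphi$, this was done deterministically by
Artmann, Weismantel and Zenklusen \cite{AWZ}.
\end{itemize}

\item[] ({\bf Theorem \ref{thm_periodic}}) \emph{When $d$ is fixed and the period of $f$ is
a fixed prime power, we can solve $P(\calF,c,f,W)$ in polynomial time.}
\begin{itemize}
\item[$\bullet$] This includes optimization over totally unimodular systems with
congruency constraints of prime-power modulus. N\"agele, Santiago and Zenklusen
\cite{NSaZ} solved the feasibility problem for one congruence modulo $3$. They also
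treated optimization for network matrices with unary-encoded costs, and, for prime-power
moduli, for transposes of network matrices.
\end{itemize}

\item[] ({\bf Theorem \ref{thm_delta}}) \emph{For every fixed prime power $\Delta$,
strictly $\Delta$-modular integer programs can be solved in polynomial time.}
\begin{itemize}
\item[$\bullet$] The best previous results that we know are optimization for $\Delta\le2$
\cite{AWZ} and randomized feasibility testing for $\Delta\le4$ \cite{NNSZ}. Optimization
appears to be new already for $\Delta=3$, and feasibility for $\Delta=5$.
\end{itemize}

\item[] ({\bf Theorem \ref{thm_mi}}) \emph{For two vectorial matroids over a finite field,
we can find in polynomial time a minimum-cost common base at which a given polynomial of
fixed degree does not vanish.}
\begin{itemize}
\item[$\bullet$] This is the tool that we use for network matrices. Determinant methods
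such as those of \cite{BLOW,CGM} give it for unary-encoded costs. Here the costs are
binary encoded.
\end{itemize}
\end{enumerate}

We do not settle the conjecture. Moduli with two distinct prime factors, matrices with
maximal minors of different nonzero sizes, and derandomization are all left open.

Like \cite{AWZ,NNSZ,NSaZ}, we use Seymour's decomposition. The difficulty in that approach
is to replace one side of a sum by something small while retaining its effect on the
congruence, which is a nonlinear function of what crosses the separation. We keep this
nonlinearity as it is. It is a polynomial of bounded degree, and we solve the basic
pieces under polynomial side conditions. Only the \emph{cost} of the discarded side has to
be simulated, and a small network does that.

Background on total unimodularity, matroids and submodular functions is in
\cite{Sch86,Sch03,Truemper}. In \S\ref{sec_mi}, we prove Theorem \ref{thm_mi}, which is the
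only source of randomness. In \S\ref{sec_dec}, we arrange Seymour's decomposition as a
tree and study the value functions of its subtrees. In \S\ref{sec_core}, we solve the
problem that arises at one node of the tree. In \S\ref{sec_alg}, we assemble the algorithm
and derive its consequences. Throughout, $D\ge1$ is a fixed bound on the degree.

\section{Polynomial side conditions in vectorial matroid intersection}\label{sec_mi}

Let $\F$ be a finite field, let $A_1,A_2\in\F^{r\times n}$, and let
$\varphi=\sum_{|Q|\le D}\varphi_Q\,x^Q$ be a multilinear polynomial over $\F$. Here
$x^Q=\prod_{e\in Q}x_e$. For an $r$-set $B$ of columns, let $\gamma_B$ be the product of the
two minors on $B$ and of the value of $\varphi$ at the characteristic vector of $B$. We call
$B$ \emph{admissible} if $\gamma_B\neq0$.

For $c\in\Z^n_+$, let $\mu(c)$ be the least cost of an admissible set, and put
\[
G_c(x;\lambda):=\sum_B\gamma_B\,\lambda^{c(B)-\mu(c)}\,x^B .
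\]
We will introduce the bits of $c$ one at a time, keeping $G_c$ only modulo $\lambda^n$.
The point is that this truncation is determined by polynomially many of its values. Cost
scaling was applied to noncommutative determinants in \cite{HI}. Our rank bound is in the
spirit of Ne\v{c}iporuk's counting of subfunctions \cite{Nec}, and we use it much as one
uses flat extensions of moment matrices \cite{CF}.

\subsection{A rank bound}

A \emph{frame} is a pair $a,a'\in\F^n$. For $S\subseteq\{1,\dots,n\}$, let $a^S$ be the
point that agrees with $a'$ on $S$ and with $a$ elsewhere. Fix constants $t$ and $t'>D$ with
\[
2^t>\rho,\qquad \binom{t'}{D}>\rho,\qquad\mbox{where }\rho:=(t+1)^{5D},
\]
and put $s:=t+t'$. If $|S|=s$, let $T$ consist of the first $t$ elements of $S$. Let $H_S$
be the matrix with rows $I\subseteq T$, columns $J\subseteq S\setminus T$ with $|J|=D$, and
entries $G_c(a^{I\cup J};\lambda)$.

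\begin{lemma}\label{lem_rank}
For every $c$ and every frame, $H_S$ has rank at most $\rho$ over $\F(\lambda)$.
\end{lemma}

\begin{proof}
Let $g(x):=\det\big(A_1\diag(\lambda^{c_e}x_e)A_2^\top\big)$. By the Cauchy--Binet formula,
$\lambda^{\mu(c)}G_c=\sum_Q\varphi_Q\,x^Q\partial_Q\,g$. Write $g_J$ for $\partial_Jg$ with
the variables outside $T$ set equal to $a$. We claim that the polynomials $g_J$, with
$J\cap T=\emptyset$ and $|J|\le2D$, span a space of dimension at most $(t+1)^{4D}$.

Let $M$ be the matrix whose determinant is $g(a)$, and suppose first that $M$ is
invertible. With $C:=A_2^\top M^{-1}A_1\diag(\lambda^{c_e})$ and $y:=x-a$, we have
\[
g_J=\det M\sum_{I\subseteq T}\det C[I\cup J,\,I\cup J]\;y^I .
\]
In each minor, group the permutations by the set $I'\subseteq I$ of rows sent into $J$ and
the set $I''\subseteq I$ of columns reached from $J$. Note that $|I'|=|I''|\le2D$. The group
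$(I',I'')$ contributes $\pm\det C[I\setminus I',I\setminus I'']$, with a sign independent
of $J$, times a factor depending only on $I',I'',J$. So every $g_J$ is a combination of
fixed polynomials, one for each pair $(I',I'')$, and the claim follows. The dimension is
the rank of a matrix whose entries are polynomials in the entries of $M$. Hence the bound
persists when $M$ is singular.

Column $J$ of $H_S$ lists values of the polynomial in $x_T$ obtained from $G_c$ by setting
the other variables equal to $a^J$. By Taylor expansion at $a$, that polynomial is a
combination of the polynomials $x^Q\partial_Q\,g_{J'}$ with $Q\subseteq T$, $|Q|\le D$ and
$|J'|\le2D$. There are at most $(t+1)^D$ sets $Q$.
\end{proof}

\subsection{Tables}

Let $\calO:=\F[\lambda]/(\lambda^n)$. The \emph{table} of $G_c$ at a frame consists of the
values $G_c(a^S;\lambda)\in\calO$ for $|S|<s$. From now on, we read $H_S$ over $\calO$. To
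\emph{flip} a frame on $R$ is to exchange $a_e$ and $a'_e$ for $e\in R$. This replaces $a^S$
by $a^{S\triangle R}$.

Call a row or column of $H_S$ \emph{redundant} if it is an $\calO$-combination of the
others. Redundancy is an equality between the ranks of two matrices over $\F$, whose
entries are polynomials in the frame. We call a frame \emph{generic} for $c$ if
\begin{enumerate}
\item[(i)] $a_e\ne a'_e$ for all $e$, and $G_c(a;0)\ne0$;
\item[(ii)] for all $R\subseteq S$ with $|S|=s$, all of these ranks are the same at the
frame flipped on $R$ as at a frame of indeterminates.
\end{enumerate}
Each condition is guaranteed by the nonvanishing of one nonzero polynomial in the frame.
The product of these polynomials has degree polynomial in $n$.

\begin{lemma}\label{lem_move}
Given the table of $G_c$ at a generic frame, an index $e$ and a scalar $\sigma$, we can
compute in polynomial time the table at the frame in which $a_e,a'_e$ are multiplied by
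$\sigma$.
\end{lemma}

\begin{proof}
Because $G_c$ is affine in $x_e$ and $a_e\ne a'_e$, the new entry for $S$ is a known
combination of the old values at $a^{S\setminus e}$ and $a^{S\cup e}$. So it suffices to
compute $G_c(a^S)$ when $|S|=s$.

All entries of $H_S$ are in the table. By Lemma \ref{lem_rank}, its row module over the
principal ideal domain $\F[\lambda]$ has $\rho$ generators, and so the same holds over
$\calO$. The ring $\calO$ is local, so by Nakayama's lemma some $\rho$ of the rows
generate. Hence we can find a redundant row $I_0$, and likewise a redundant column $J_0$.

Flip the frame on $R:=S\setminus(I_0\cup J_0)$, and let $H'$ be the resulting matrix. By
(ii), row $I_0$ and column $J_0$ are redundant in $H'$ too. The entry of $H'$ at
$(I_0,J_0)$ is $G_c(a^S)$. Every other entry belongs to a proper subset of $S$, and so is
known. Write
\[
H'=\begin{pmatrix}H^\circ&\kappa\\ \eta&G_c(a^S)\end{pmatrix}.
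\]
Because the row is redundant, we can solve $\alpha H^\circ=\eta$ for $\alpha$ by linear
algebra over $\F$. Because the column is redundant, some $\beta$ has $H^\circ\beta=\kappa$
and $\eta\beta=G_c(a^S)$. Then $\alpha\kappa=\alpha H^\circ\beta=\eta\beta=G_c(a^S)$.
\end{proof}

\subsection{Scaling}

\begin{theorem}\label{thm_mi}
For every fixed $D$, there is a randomized polynomial-time algorithm that, given
$A_1,A_2,\varphi$ and a binary-encoded $c\in\Z^n$, finds an admissible set of minimum cost
or reports that none exists.
\end{theorem}

\begin{proof}
All admissible sets have the same size, so we may assume $c\ge0$. Replace $c_e$ by
$2^nc_e+2^{e-1}$. The last $n$ bits of $\mu(c)$ then spell out an optimal set, so it
suffices to compute $\mu(c)$. Pass to a sufficiently large extension of $\F$, and choose
a frame uniformly at random.

We compute the table of $\sum_B\gamma_Bx^B=\sum_Q\varphi_Qx^Q\partial_Q\det(A_1\diag(x)A_2^\top)$
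by evaluating determinants. If its value at $a$ is zero, we report that there is no
admissible set. Otherwise we have the table of $G_0$, and $\mu(0)=0$.

It remains to pass from a cost vector $c'$ to $c''=2c'+\epsilon$, where
$\epsilon\in\{0,1\}^n$. Let $G^{(j)}$ be the part of $G_{c'}$ with $\epsilon(B)=j$.
Multiplying each $x_e$ by $\sigma^{\epsilon_e}$ turns $G_{c'}$ into
$\sum_j\sigma^jG^{(j)}$. For each of $n+1$ fixed distinct nonzero values of $\sigma$, at
most $n$ applications of Lemma \ref{lem_move} give the table of this polynomial at the
original frame. Interpolation then gives the tables of all $G^{(j)}$. Now
\[
\sum_j\lambda^jG^{(j)}(x;\lambda^2)=\lambda^\nu\,G_{c''}(x;\lambda),\qquad
\mbox{where }\ 0\le\nu:=\mu(c'')-2\mu(c')\le n .
\]
We know the left side modulo $\lambda^{2n}$ at every point of the table. By (i), $\nu$ is
its order of vanishing in $\lambda$ at the point $a$. Dividing by $\lambda^\nu$ gives the
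table of $G_{c''}$ modulo $\lambda^n$, and we also obtain $\mu(c'')$.

The algorithm is correct if polynomially many frames are generic for cost vectors that
depend only on the input. Each of these frames is the image of the random frame under a
fixed invertible diagonal map. By Schwartz's lemma \cite{Schwartz}, a field whose elements
have polynomially many bits makes the failure probability exponentially small.
\end{proof}

\section{Decomposition of unimodular systems}\label{sec_dec}

\subsection{Connectors and splits}

A \emph{circuit} of a finite family of vectors is a linear dependence of minimal support.
The family is \emph{unimodular} if every circuit can be scaled to have nonzero coefficients
$\pm1$, and we always scale in this way. The columns of a totally unimodular matrix form a
unimodular family. Conversely, a unimodular family has a totally unimodular matrix when it
is written in a basis chosen from its members. Every integer dependence is a
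\emph{conformal} sum of circuits, meaning that no cancellation occurs in any coordinate.

A \emph{connector} $Z$ is the empty set, a single nonzero vector, or a \emph{triangle}:
three vectors that span a plane and sum to zero.

\begin{lemma}\label{lem_glue}
Suppose that $E_1\cup Z$ and $E_2\cup Z$ are unimodular and that their spans meet in
$\spn Z$. Then $E_1\cup E_2$ is unimodular. Moreover, the part in $E_1$ of any circuit sums
to a vector of $\{0\}\cup\pm Z$.
\end{lemma}

\begin{proof}
Consider a circuit that meets both sides. Its two parts are independent, and their spans
meet in a line $\R w\subseteq\spn Z$. So at least one part $P$ has
$\spn P\cap\spn Z=\R w$.

We claim that $w$ is parallel to a member of $Z$. Otherwise $Z=\{z_1,z_2,z_3\}$ and
$w=\alpha z_1+\beta z_2=(\alpha-\beta)z_1-\beta z_3$, where $\alpha$, $\beta$ and
$\alpha-\beta$ are nonzero. Each of $P\cup\{z_1,z_2\}$ and $P\cup\{z_1,z_3\}$ has a unique
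dependence, so $|\alpha|=|\beta|=|\alpha-\beta|$. This is impossible.

Each part, together with that member of $Z$, is therefore a circuit of a unimodular
family. Both assertions follow.
\end{proof}

Let $S$ be a unimodular set of nonzero, pairwise nonparallel vectors. It is \emph{graphic}
if, up to signs and a linear isomorphism, it consists of the vectors $\delta_a-\delta_b$
for the arcs $ab$ of a digraph, where $\delta_a$ is a unit vector. It is \emph{cographic}
if, up to signs, its members correspond to the arcs of a connected digraph so that the
dependences are the \emph{tensions} $\pi(\mathrm{head})-\pi(\mathrm{tail})$.

A \emph{split} of $S$ consists of unimodular sets $S_1,S_2$, both containing a connector
$Z$, such that $S\subseteq\pm(S_1\cup S_2)$, $\spn S_1\cap\spn S_2=\spn Z$, and each $S_i$
spans a proper subspace of $\spn S$. We use Seymour's theorem \cite{Seymour} in the
following algorithmic form (see \cite[Chapters 19--20]{Sch86} and \cite{Truemper}).

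\begin{proposition}[Seymour]\label{prop_seymour}
If $S$ has rank at least $6$, then in polynomial time we can find a graphic
representation, a cographic representation, or a split of $S$.
\end{proposition}

Here the splits are the usual $1$-, $2$- and $3$-sums. For a $3$-sum with off-diagonal
blocks $ab^\top$ and $dc^\top$, the connector is $\{(a,0),(0,d),-(a,d)\}$. The spans are
proper because $S$ has no parallel vectors. The exceptional matroid $R_{10}$ has rank $5$.

We also split certain cographic sets, as in \cite{DK}. The graph of a cographic $S$ is
$3$-edge-connected, and the triangles of $S$ are its $3$-edge cuts. A loop gives a split with
$Z=\emptyset$. Suppose that there is no loop, and that some $3$-edge cut $Z$ has at least
two vertices on each side. Let $S_i$ consist of $Z$ and the edges inside side $i$. Every
tension is a sum of a tension supported on $S_1$ and one supported on $S_2$, so the spans
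meet in $\spn Z$. By counting degrees, each side contains a cycle, so both spans are
proper. Thus we have a split. If neither kind of split exists, then every triangle is the
set of edges at a vertex of degree three, and we call $S$ \emph{reduced cographic}.

\subsection{The tree}\label{sec_tree}

Let $u_e$ be the columns of $U$. We may assume that they are nonzero: for a zero column,
add an equation making $x_e$ equal to a new free variable.

We build a tree whose nodes hold \emph{terms}. A term is either a variable $e$, with
connector $\{u_e\}$, or an edge of the tree, called a \emph{link}, which has a connector and
is a term of both of its ends. The \emph{vectors of a node} are those in the connectors of
its terms, taken once each up to sign. We maintain that the vectors of each node are
unimodular, and that
\begin{equation}\label{eq_sep}
\mbox{the vectors on the two sides of each link have spans meeting in the span of its connector.}
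\end{equation}

Start with one node holding all the variables. While some node has rank at least $6$ and is
neither graphic nor reduced cographic, take a split $S_1,S_2,Z$ of its vectors. Replace it
by two nodes joined by a link with connector $Z$, and give each old term to a side $S_i$
that contains its connector up to signs. This is possible also for a triangle. If two of
its vectors lie in $\pm S_1$ and the third lies in $\pm S_2$, then the third lies in
$\spn Z$, and hence in $\pm Z$ by the unimodularity of $S_2$.

Property \eqref{eq_sep} is preserved for old links, whose sides keep their spans. For the
new link, consider a linear dependence among the vectors of all nodes. The contribution of
the subtree behind each old link at the split node lies in the span of that link's
connector. So a vector common to the spans of the two new sides lies in
$\spn S_1\cap\spn S_2=\spn Z$.

A node of rank $r\ge6$ is replaced by nodes of ranks $r_1,r_2<r$ with $r_1+r_2\le r+2$.
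Hence the sum of $\max\{r-2,1\}$ over all nodes does not increase, and there are at most
$n$ nodes at the end.

We make two further changes.
\begin{enumerate}
\item At each node constructed so far, whenever several terms have the same connector $Z$
up to signs, we move them to a new node, attached by a link with connector $Z$. The new
node is graphic, and \eqref{eq_sep} is preserved as above.
\item We root the tree. For each link, we add to its lower node one new variable for each
vector of its connector, with cost $0$ and both bounds $0$.
\end{enumerate}
By Lemma \ref{lem_glue}, applied along the tree, the enlarged system is unimodular. It is
equivalent to the original one, and we keep the same notation for it. Every node is now
graphic, or reduced cographic with no two terms having the same triangle, or of rank at
most $5$ with a bounded number of terms.

\subsection{Proximity and value functions}\label{sec_value}

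Let $p$ be a prime. A function $\psi:\Z^n\to\F_p$ has \emph{degree at most $D$} if it is an
$\F_p$-combination of the products $\prod_e\binom{x_e}{k_e}$ with $\sum_ek_e\le D$. It is
specified by its coefficients. These functions are the reductions of the integer-valued
polynomials of degree at most $D$, so the class is closed under integer affine
substitutions.

\begin{lemma}\label{lem_sparse}
If $\psi$ has degree at most $D$ and $\psi(z+w_1+\dots+w_N)\ne0$, then
$\psi(z+\sum_{j\in J}w_j)\ne0$ for some $J$ with $|J|\le D$.
\end{lemma}

\begin{proof}
On $\{0,1\}^N$, the function $y\mapsto\psi(z+\sum y_jw_j)$ is a nonzero multilinear
polynomial of degree at most $D$. Let $J$ be the support of a monomial of least degree.
\end{proof}

Given $\varphi$ of degree at most $D$, we want to solve
\[
\tag*{$Q(\calF,c,\varphi)$:}
\min\left\{c^\top x\ :\ x\in\calF,\ \varphi(x)\ne0\right\}.
\]
Assume for now that the linear relaxation, without $\varphi$, has an optimum. Translate an
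integer optimum to the origin, so that $b=0$ and $c^\top x\ge0$ on $\calF$.

Write a feasible point of $Q(\calF,c,\varphi)$ as a conformal sum of circuits. All partial
sums lie in $\calF$, and each circuit has nonnegative cost. By Lemma \ref{lem_sparse},
\begin{equation}\label{eq_prox}
\mbox{if $Q(\calF,c,\varphi)$ is feasible, then some optimum $x^*$ is a sum of at most $D$ circuits.}
\end{equation}
For linear congruences, this is the proximity argument of \cite{NSaZ}.

Next we turn the bounds into penalties. Let $\mathrm{viol}(x)$ be the total amount by which
$x$ violates them, and define the separable convex function
\[
h(x):=c^\top x+\big((D+2)\|c\|_1+1\big)\,\mathrm{viol}(x).
\]
If $x$ is an integer dependence, then deleting at most $\mathrm{viol}(x)$ circuits from a
conformal decomposition leaves a point of $\calF$. Hence
$c^\top x\ge-\|c\|_1\mathrm{viol}(x)$. It follows that $h\ge0$ on dependences, and that
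\begin{equation}\label{eq_pen}
\mbox{every integer dependence $x$ with $h(x)\le D\|c\|_1$ lies in $\calF$.}
\end{equation}

Let $i$ be a term with connector $Z_i$. Let $X_i$ be its variable or, if it is a link, the
set of variables below it. The \emph{boundary} of $y\in\Z^{X_i}$ is
$\sum_{e\in X_i}y_eu_e$. Let $\Lambda_i$ be the lattice generated by $Z_i$, and let
$\Omega_i\subseteq\Lambda_i$ be the set of sums of at most $D$ vectors of $\pm Z_i$. The
size of $\Omega_i$ is bounded by a constant. For $v\in\Lambda_i$, put
\[
f_i(v):=\min\left\{h(y)\ :\ y\in\Z^{X_i}\mbox{ has boundary }v\right\}.
\]
This problem is feasible because $X_i$ contains a copy of $Z_i$, and it is bounded because
$h\ge0$ on dependences. By unimodularity, it is a linear program. So $f_i$ extends to a
convex function on $\spn Z_i$, and we can compute an integer optimum $\zeta_i(v)$ in
polynomial time. We fix one such optimum for each $v$ and call it \emph{canonical}.

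\begin{lemma}\label{lem_rhombus}
If $Z_i$ is a triangle and $u,u'\in Z_i$ are distinct, then for all $v\in\Lambda_i$,
\begin{equation}\label{eq_rh}
f_i(v+u)+f_i(v+u')\ \ge\ f_i(v)+f_i(v+u+u').
\end{equation}
\end{lemma}

\begin{proof}
Let $y:=\zeta_i(v+u)$ and $y':=\zeta_i(v+u')$. Adjoin new copies of $u$ and $u'$ to $X_i$,
with coefficients $-1$ and $+1$. This extends $y-y'$ to a dependence, which we decompose
conformally into circuits. Because $u-u'\notin\{0\}\cup\pm Z_i$, Lemma \ref{lem_glue} shows
that no circuit contains both new vectors. So some $C\in\{0,\pm1\}^{X_i}$, conformal to
$y-y'$, has boundary $u$. Then $y-C$ and $y'+C$ have boundaries $v$ and $v+u+u'$. By
separable convexity, $h(y-C)+h(y'+C)\le h(y)+h(y')$.
\end{proof}

\section{The problem at a node}\label{sec_core}

Fix a node. Some of its terms, including the link to its parent, are \emph{frozen} at
prescribed values $v_i\in\Omega_i$. The others are \emph{free}. We are given an
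$\F_p$-valued function $\Psi$ of the values $v_i\in\Lambda_i$ of the free terms. It is a sum
of polynomially many efficiently computable functions, each depending on at most $D$ of
these values.

A \emph{solution} is a choice of the free values such that the sum of all the $v_i$ is zero
and $\Psi\ne0$. Its cost is the sum of $f_i(v_i)$ over the free terms. A solution is
\emph{short} if $v_i\in\Omega_i$ for all $i$. The \emph{node problem} asks for a solution
that costs no more than any short solution. If there is no short solution, then we may
return any solution or none.

If the node has a bounded number of terms, then we enumerate the short solutions. The two
other cases follow.

\subsection{Cographic nodes}

The next lemma adapts the enumeration argument of N\"agele, Sudakov and Zenklusen
\cite{NSuZ}.

\begin{lemma}\label{lem_anchor}
Let $\calP\subseteq\Z^V$ be finite and closed under componentwise minimum $\wedge$ and
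maximum $\vee$. Let $F$ be submodular and injective on $\calP$. Let $\Psi$ be a sum of
functions that each depend on at most $k$ coordinates, and let $\pi^*$ minimize $F$ subject
to $\Psi\ne0$. Then there is a set of at most $2k$ coordinates such that $\pi^*$ minimizes
$F$ among all points of $\calP$ that agree with $\pi^*$ on this set.
\end{lemma}

\begin{proof}
Call $\pi\le\pi^*$ \emph{closed} if it minimizes $F$ on
$\{\sigma\in\calP:\pi\le\sigma\le\pi^*\}$. If $\pi,\pi'$ are closed and
$\pi\wedge\pi'\le\sigma\le\pi^*$, then submodularity gives
$F(\sigma)\ge F(\sigma\wedge\pi)\ge F(\sigma\wedge\pi\wedge\pi')=F(\pi\wedge\pi')$. So
$\pi\wedge\pi'$ is closed. A closed point other than $\pi^*$ is cheaper than $\pi^*$, so
$\Psi$ vanishes there.

For $|Q|\le k$, let $\pi^Q$ minimize $F$ among the points $\pi\le\pi^*$ that agree with
$\pi^*$ on $Q$. This point is closed. Consider
\[
\sum_{\mathcal A}(-1)^{|\mathcal A|}\ \Psi\Big(\pi^*\wedge\bigwedge_{Q\in\mathcal A}\pi^Q\Big),
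\]
where $\mathcal A$ runs over all families of such sets $Q$. A summand of $\Psi$ that depends
only on $Q$ is unaffected by adding $Q$ to $\mathcal A$, so the sum is zero. If every $\pi^Q$
differed from $\pi^*$, then the sum would equal $\Psi(\pi^*)\ne0$. Hence $\pi^{Q_1}=\pi^*$
for some $Q_1$. Reversing the order gives a corresponding set $Q_2$ for the points
$\pi\ge\pi^*$. If $\pi$ agrees with $\pi^*$ on $Q_1\cup Q_2$, then
$F(\pi)\ge F(\pi\wedge\pi^*)+F(\pi\vee\pi^*)-F(\pi^*)\ge F(\pi^*)$.
\end{proof}

\begin{proposition}\label{prop_cographic}
The node problem at a reduced cographic node can be solved in polynomial time.
\end{proposition}

\begin{proof}
Each triangle term consists of the edges at a vertex of degree three, its \emph{center},
and distinct terms have distinct centers. Subdivide every edge into one piece for each term
that uses its vector. Give each triangle term the three pieces at its center. The choices
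of values with $\sum v_i=0$ are then exactly those induced by integer potentials $\pi$ on
the vertices.

A term with a single vector $u$ has $v_i=(\pi_a-\pi_b)u$, where $a,b$ are the ends of its
piece. A triangle term has $v_i=\pi_au_1+\pi_bu_2+\pi_cu_3$, where $a,b,c$ are the neighbors
of its center and $u_1+u_2+u_3=0$. The potentials of the centers play no role. Let $V$ be
the set of other vertices, and fix one potential in $V$ at $0$.

The condition $v_i\in\Omega_i$ says that the potentials involved in term $i$ differ by at
most $D$. Freezing a term fixes their differences. So these conditions define a set
$\calP\subseteq[-D|V|,D|V|]^V$, closed under $\wedge$ and $\vee$. The cost is a submodular
function of $\pi$, by the convexity of $f_i$ for single vectors and by \eqref{eq_rh} for
triangles. Adding a small linear function makes it injective without reversing any strict
inequality.

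Lemma \ref{lem_anchor} applies with $k=3D$. We enumerate the sets of at most $6D$
coordinates and their values. For each choice, we minimize a submodular function over a
lattice of polynomial height that is given by difference constraints. This takes
polynomial time \cite[\S49.3]{Sch03}. We return the best minimizer with $\Psi\ne0$.
\end{proof}

\subsection{Graphic nodes}

At a graphic node, the value of a triangle term is a vector of net supplies at three
vertices. We show that its cost function is that of a small network. The functions in the
next lemma are, up to sign, the hives of \cite{KT}. The network is a min-plus relative of
the planar networks of total positivity \cite{Brenti}. Let
$\Sigma_m:=\{\alpha\in\Z^3_+:\alpha_1+\alpha_2+\alpha_3=m\}$.

\begin{lemma}\label{lem_network}
Let $f$ be the restriction to $\Sigma_m$ of a finite convex function on the plane of
$\Sigma_m$. Suppose that, for $\gamma\in\Sigma_{m-2}$ and $\{i,j,k\}=\{1,2,3\}$,
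\begin{equation}\label{eq_hive}
f(\gamma+2e_k)+f(\gamma+e_i+e_j)\ \ge\ f(\gamma+e_k+e_i)+f(\gamma+e_k+e_j).
\end{equation}
Then we can construct an acyclic network with sources $1,2$, sink $3$ and $O(m^2)$ arcs,
having unit capacities on all arcs and inner nodes, with the following property. Every flow
has value at most $m$, and for $\alpha\in\Sigma_m$ the least cost of a flow that sends
$\alpha_1$ units from $1$ and $\alpha_2$ units from $2$ is $f(\alpha)-f(0,0,m)$.
\end{lemma}

\begin{proof}
The inner nodes are the points $\beta\in\Sigma_{m-1}$. The \emph{row} of a point is its
third coordinate. Write $\beta^i:=f(\beta+e_i)$, and for $\gamma\in\Sigma_{m-2}$ write
$\gamma^i:=f(\gamma+e_j+e_k)$, where $\{i,j,k\}=\{1,2,3\}$. For $i=1,2$, the arcs are
\begin{itemize}
\item from source $i$ to each $\beta$ in row $0$, with cost $\beta^i$;
\item from $\gamma+e_i$ to $\gamma+e_3$, for each $\gamma$, with cost $\gamma^i-\gamma^3$;
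\item from each $\beta$ to the sink, with cost $-\beta^3$.
\end{itemize}
Row $0$ has $m$ nodes, so every flow has value at most $m$.

\emph{A flow of the stated cost.} Let $\alpha=(a,b,c)$. Send paths from source $1$ along the
lines $\beta_1=0,\dots,a-1$, and from source $2$ along the lines $\beta_2=0,\dots,b-1$, as
far as row $c$. These paths are disjoint and fill that row. By telescoping, a path from
source $i$ has cost $\beta^i$ on reaching $\beta$. Continue every path with $\beta_2$
constant until $\beta_1=0$, and then go to the sink. If the path meets row $c$ at $\beta$
and leaves from $\tilde\beta$, this adds $\tilde\beta^2-\beta^2-\tilde\beta^3$. Summing over
the paths gives
\[
\big(f(a,b,c)-f(0,a+b,c)\big)+\big(f(0,a+b,c)-f(0,0,m)\big).
\]

\emph{No flow is cheaper.} Subtracting a linear function from $f$ changes the cost of a flow
with supplies $\alpha_1,\alpha_2$ by the same amount as $f(\alpha)-f(0,0,m)$. So, using a
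subgradient, we may assume that $f$ is minimized at $\alpha$. It then suffices to show that
\emph{every} flow costs at least $\min f-f(0,0,m)$. Define
\[
\mathrm{out}(\beta):=\max\{\min(\beta^1,\beta^2),\ \beta^3\},\qquad
\mathrm{in}(\beta):=
\begin{cases}
\min(\beta^1,\beta^2)&\mbox{in row }0,\\
\max\{\min(\gamma^1,\gamma^2),\ \gamma^1+\gamma^2-\gamma^3\}&\mbox{if }\beta=\gamma+e_3.
\end{cases}
\]
For $\beta=\gamma+e_3$, we have $\{\beta^1,\beta^2\}=\{\gamma^1,\gamma^2\}$, and
$\beta^3\ge\gamma^1+\gamma^2-\gamma^3$ by \eqref{eq_hive}. So $\mathrm{out}\ge\mathrm{in}$ at
every node. For $\beta=\gamma+e_1$, we have $\beta^1\ge\gamma^3+\gamma^2-\gamma^1$,
$\beta^2=\gamma^3$ and $\beta^3=\gamma^2$. Hence
$\mathrm{out}(\gamma+e_1)+\gamma^1-\gamma^3\ge\mathrm{in}(\gamma+e_3)$, and symmetrically for
$\gamma+e_2$. An arc from a source to $\beta$ costs at least $\mathrm{in}(\beta)$, and the
arc from $\beta$ to the sink costs at least $-\mathrm{out}(\beta)$. As the paths of a flow
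are disjoint, every flow costs at least $-Y$, where
\[
Y:=\sum_\beta\big(\mathrm{out}(\beta)-\mathrm{in}(\beta)\big)
=\sum_\beta\big(\beta^3-\min(\beta^1,\beta^2)\big)^+
-\sum_\gamma\big(\max(\gamma^1,\gamma^2)-\gamma^3\big)^+ .
\]

Let $m_t$ be the minimum of $f$ on row $t$ of $\Sigma_m$. Fix $t<m$ and put $s:=m-t$,
$a_k:=f(k,s-k,t)$ and $b_k:=f(k-1,s-k,t+1)$. The points $\beta,\gamma$ in row $t$ contribute
\[
Y_t=\sum_{k=1}^{s}\big(b_k-\min(a_{k-1},a_k)\big)^+
-\sum_{k=1}^{s-1}\big(\max(b_k,b_{k+1})-a_k\big)^+ .
\]
Let $l$ be any minimizer of the convex sequence $a$. The first sum consists of the terms
$(b_k-a_k)^+$ for $k\le l$ and $(b_{k+1}-a_k)^+$ for $k\ge l$. For $k\ne l$, such a term is
at most the $k$-th term of the second sum. Comparing the terms for $k=l$, we get
$Y_t\le(\min(b_l,b_{l+1})-a_l)^+$, where an undefined $b$ is omitted.

By \eqref{eq_hive}, $a_k-a_{k-1}\le b_{k+1}-b_k\le a_{k+1}-a_k$. So $b$ is minimized at $l$
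or $l+1$, and $Y_t\le(m_{t+1}-m_t)^+$. This also shows that we can choose minimizers in all
rows so that consecutive ones are adjacent. Three consecutive minimizers either are
collinear, or the outer two have the form $\gamma+e_1+e_2$ and $\gamma+2e_3$. In both cases
$m_{t-1}+m_{t+1}\ge2m_t$, by convexity or by \eqref{eq_hive}. Therefore
$Y\le\sum_t(m_{t+1}-m_t)^+=f(0,0,m)-\min f$.
\end{proof}

\begin{proposition}\label{prop_graphic}
The node problem at a graphic node can be solved in randomized polynomial time.
\end{proposition}

\begin{proof}
Identify the values $v_i$ with vectors of net supplies at the vertices of the graph. We
replace each free term by a network with unit capacities.

For a single vector $u=\delta_a-\delta_b$, take $2D$ parallel arcs from $a$ to $b$, whose
costs are the successive increments of $f_i$ from $-Du$ to $Du$. A flow of value $k$
represents $v_i=(k-D)u$. For a triangle, write $v_i=\alpha-(D,D,D)$ on its three vertices.
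Then \eqref{eq_rh} becomes \eqref{eq_hive}, and we take the network of Lemma
\ref{lem_network} with $m=3D$, splitting its inner nodes into arcs. A term with empty
connector has $v_i=0$ and needs no arcs.

In each case, every $v_i\in\Omega_i$ is represented, and the cheapest flow representing a
given $v_i$ costs $f_i(v_i)$ plus a constant. The equation $\sum v_i=0$ prescribes the net
outflow at every vertex of the combined digraph. Each $v_i$ is determined by the flow on
at most $6D$ arcs. So $\Psi$ is a polynomial over $\F_p$ of degree at most $6D^2$ in the
$0/1$ arc variables, and we can write it down. It remains to find a cheapest $0/1$ flow with
$\Psi\ne0$.

Form a bipartite graph with one left vertex for each arc. On the right, take as many copies
of each vertex as its outdegree minus its prescribed net outflow. (If this is negative,
there is no flow.) Join each arc to the copies of its head, at the cost of the arc, and to
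the copies of its tail, at cost $0$. The perfect matchings correspond to the flows, an arc
carrying flow when it is matched to its head. The arc variables are linear in the matching
variables, and perfect matchings are the common bases of two partition matroids. So
Theorem \ref{thm_mi} applies.
\end{proof}

\section{Randomized algorithm for totally unimodular systems}\label{sec_alg}

\subsection{The algorithm}

We process the tree from the leaves upward. For each term we keep a small representative
list, as in the rank-based method for dynamic programming \cite{BCKN}.

Call $y\in\Z^{X_i}$ \emph{short} if, for $j=i$ and for every term $j$ below $i$, the
restriction of $y$ to $X_j$ has its boundary in $\Omega_j$. For $v\in\Omega_i$, a list
$L_i(v)$ of vectors in $\Z^{X_i}$ with boundary $v$ is \emph{representative} if the following
holds. Whenever $\psi$ has degree at most $D$, and $y$ is short with boundary $v$ and
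$\psi(y)\ne0$, some $y'\in L_i(v)$ has $\psi(y')\ne0$ and $h(y')\le h(y)$. For a variable,
the unique vector with boundary $v$ is such a list. We regard the root as having a parent
link with empty connector.

\begin{lemma}\label{lem_step}
Let $i$ be the parent link of a node, and suppose that we have representative lists of
polynomial size for all other terms of that node. Given $v\in\Omega_i$ and $\psi$ of degree
at most $D$, we can in randomized polynomial time return either nothing or a vector
$y'\in\Z^{X_i}$ with boundary $v$ and $\psi(y')\ne0$. If some short $y$ has boundary $v$ and
$\psi(y)\ne0$, then a vector is returned, and $h(y')\le h(y)$.
\end{lemma}

\begin{proof}
Enumerate all sets $J$ of at most $D$ terms other than $i$, together with values
$v_j\in\Omega_j$ and vectors $y_j\in L_j(v_j)$ for $j\in J$. For each choice, freeze these
terms, and freeze $i$ at $-v$. Let $\Psi$ be the value of $\psi$ at the vector that equals
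$y_j$ on $X_j$ for $j\in J$, and equals $\zeta_j(v_j)$ on $X_j$ for each free $j$. Each
product of binomials in $\psi$ involves at most $D$ coordinates, so $\Psi$ has the form
required in \S\ref{sec_core}. Solve the node problem, using enumeration or Proposition
\ref{prop_cographic} or \ref{prop_graphic}. Return the cheapest vector obtained.

Let $y$ be as in the statement, and let $v_j\in\Omega_j$ be the boundary of its restriction
to $X_j$. Then $y$ arises from $(\zeta_j(v_j))_j$ by adding one correction for each term.
Every correction has boundary zero, and none decreases $h$. By Lemma \ref{lem_sparse}, we
may discard all but at most $D$ of the corrections and keep $\psi\ne0$. Let $J$ be the set
of terms whose corrections remain.

For each $j\in J$ in turn, $\psi$ has degree at most $D$ as a function of the coordinates in
$X_j$. So we can replace that part by a member of $L_j(v_j)$, keeping $\psi\ne0$ and not
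increasing $h$. The result is a short solution of one of the node problems that we solve.
\end{proof}

\begin{theorem}\label{thm_tu}
For every fixed $D$, there is a randomized polynomial-time algorithm for
$Q(\calF,c,\varphi)$. Given a totally unimodular system, a binary-encoded $c\in\Z^n$, a
prime $p$ and a function $\varphi:\Z^n\to\F_p$ of degree at most $D$, it finds an optimal
solution or reports that the problem is infeasible or unbounded.
\end{theorem}

\begin{proof}
If the linear relaxation is infeasible, then so is the problem. If it is unbounded, then we
solve the problem with $c=0$. Because $\varphi$ is periodic along every integer ray, the
problem is then unbounded exactly when it is feasible. In the remaining case, we build the
tree of \S\ref{sec_tree} and normalize as in \S\ref{sec_value}.

We construct the lists from the leaves upward. Fix a link $i$ and $v\in\Omega_i$, and start
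with the empty list. Compute a basis of the space of functions of degree at most $D$ that
vanish on the current list, and apply Lemma \ref{lem_step} to each function in the basis. If
nothing is returned, then stop. Otherwise, append the cheapest vector returned and repeat.
The dimension of the space drops in each round, so there are at most $\binom{n+D}{D}$
rounds.

To see that the list is representative, let $y$ be short with boundary $v$. As long as some
function in the space is nonzero at $y$, the process continues and appends a vector of cost
at most $h(y)$. So at some stage all listed vectors cost at most $h(y)$, and every function
of degree at most $D$ that vanishes on them also vanishes at $y$. This is the required
property.

Finally, apply Lemma \ref{lem_step} at the root, with $v=0$ and $\psi=\varphi$. If it returns
a point of $\calF$, then we output that point, and otherwise we report infeasibility.
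Suppose that the problem is feasible. The optimum $x^*$ of \eqref{eq_prox} is short, by
\eqref{eq_sep} and Lemma \ref{lem_glue}. So we obtain an integer dependence $x$ with
$\varphi(x)\ne0$ and $h(x)\le h(x^*)=c^\top x^*\le D\|c\|_1$. By \eqref{eq_pen}, $x$ lies in
$\calF$, and hence it is optimal.

Each list is computed once, so the algorithm solves polynomially many node problems. Every
stored vector is assembled from canonical vectors with bounded boundaries, and so has
polynomial size. A union bound over the calls to Theorem \ref{thm_mi} bounds the
probability of error.
\end{proof}

\subsection{Periodic objectives and bounded subdeterminants}

Let $q$ be a power of $p$. Modulo $p$, the function $k\mapsto\binom{k}{q-1}$ has period $q$
and vanishes at $0,\dots,q-2$. Hence, for every integer $k$,
\begin{equation}\label{eq_lucas}
\binom{k-1}{q-1}\not\equiv0\pmod p\quad\Longleftrightarrow\quad k\equiv0\pmod q .
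\end{equation}

\begin{theorem}\label{thm_periodic}
Fix $d$ and a prime power $q$. Suppose that $\calF$ is given by a totally unimodular system,
that $c^\top x$ is bounded below on $\calF$, and that $f(c^\top x,Wx)$ depends on $Wx$ only
modulo $q$. Then $P(\calF,c,f,W)$ can be solved in randomized polynomial time. The same holds
when the coordinates of $Wx$ are replaced by integer polynomials $g_1(x),\dots,g_d(x)$ of
fixed degree.
\end{theorem}

\begin{proof}
For each of the $q^d$ residue vectors $r$, apply Theorem \ref{thm_tu} with
$\varphi(x):=\prod_{j}\binom{g_j(x)-r_j-1}{q-1}$, which has bounded degree. By
\eqref{eq_lucas}, this gives a cheapest point with $g(x)\equiv r\pmod q$, if there is one.
Because $f$ is non-decreasing in its first argument, one of these points is optimal. The
comparison oracle identifies it.
\end{proof}

The reduction in our last proof is the standard one \cite{AWZ,NNSZ}.

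\begin{theorem}\label{thm_delta}
For every fixed prime power $\Delta$, there is a randomized polynomial-time algorithm for
\[
\min\left\{c^\top x\ :\ Ax\le b,\ x\in\Z^n\right\},
\]
where $A\in\Z^{m\times n}$ is strictly $\Delta$-modular and $b,c$ are binary-encoded integer
vectors.
\end{theorem}

\begin{proof}
Let $\Delta$ be a power of $p$, and let $B$ be a nonsingular $n\times n$ submatrix of $A$.
The matrix $AB^{-1}$ contains an identity matrix, and its maximal minors lie in
$\{0,\pm1\}$. So it is totally unimodular. With $y=Bx$, the problem is to minimize
$c^\top B^{-1}y$ subject to $AB^{-1}y\le b$ and $y\in B\Z^n$.

The Smith normal form of $B$ expresses $y\in B\Z^n$ as $y\in\Z^n$ together with congruences
$w_j^\top y\equiv0\pmod{q_j}$, where $\prod_jq_j=\Delta$. Each $q_j$ is a power of $p$. By
\eqref{eq_lucas}, these congruences hold exactly when
$\varphi(y):=\prod_j\binom{w_j^\top y-1}{q_j-1}$ is nonzero modulo $p$. The degree of
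$\varphi$ is $\sum_j(q_j-1)<\Delta$. After we scale the objective by $\Delta$ and add slack
variables, Theorem \ref{thm_tu} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AWZ} S. Artmann, R. Weismantel, R. Zenklusen: A strongly polynomial algorithm for
bimodular integer linear programming. Proc. STOC 2017, 1206--1219.

\bibitem{BLOW} Y. Berstein, J. Lee, S. Onn, R. Weismantel: Nonlinear optimization for
matroid intersection and extensions. arXiv preprint, July 2008.

\bibitem{BCKN} H.L. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof: Deterministic single
exponential time algorithms for connectivity problems parameterized by treewidth. Inform.
and Comput. 243 (2015), 86--111.

\bibitem{Brenti} F. Brenti: Combinatorics and total positivity. J. Combin. Theory Ser. A 71
(1995), 175--218.

\bibitem{CGM} P.M. Camerini, G. Galbiati, F. Maffioli: Random pseudo-polynomial algorithms
for exact matroid problems. J. Algorithms 13 (1992), 258--273.

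\bibitem{CF} R.E. Curto, L.A. Fialkow: Solution of the truncated complex moment problem for
flat data. Mem. Amer. Math. Soc. 119 (1996).

\bibitem{DK} M. Dinitz, G. Kortsarz: Matroid secretary for regular and decomposable
matroids. SIAM J. Comput. 43 (2014), 1807--1830.

\bibitem{FJWY} S. Fiorini, G. Joret, S. Weltge, Y. Yuditsky: Integer programs with bounded
subdeterminants and two nonzeros per row. Proc. FOCS 2021, 13--24.

\bibitem{HI} H. Hirai, M. Ikeda: A cost-scaling algorithm for computing the degree of
determinants. arXiv:2008.11388 (2020).

\bibitem{KT} A. Knutson, T. Tao: The honeycomb model of $GL_n(\mathbb C)$ tensor products I.
J. Amer. Math. Soc. 12 (1999), 1055--1090.

\bibitem{NNSZ} M. N\"agele, C. N\"obel, R. Santiago, R. Zenklusen: Advances on strictly
$\Delta$-modular IPs. Proc. IPCO 2023, 393--407.

\bibitem{NNZ} M. N\"agele, C. N\"obel, R. Zenklusen: On the complexity of the odd-red
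bipartite perfect matching polytope. arXiv:2603.18232 (2026).

\bibitem{NSaZ} M. N\"agele, R. Santiago, R. Zenklusen: Congruency-constrained TU problems
beyond the bimodular case. Proc. SODA 2022, 2743--2790.

\bibitem{NSuZ} M. N\"agele, B. Sudakov, R. Zenklusen: Submodular minimization under
congruency constraints. Combinatorica 39 (2019), 1351--1386.

\bibitem{Nec} \`E.I. Ne\v{c}iporuk: A Boolean function. Soviet Math. Dokl. 7 (1966),
999--1000.

\bibitem{Sch86} A. Schrijver: Theory of Linear and Integer Programming. Wiley, 1986.

\bibitem{Sch03} A. Schrijver: Combinatorial Optimization: Polyhedra and Efficiency.
Springer, 2003.

\bibitem{Schwartz} J.T. Schwartz: Fast probabilistic algorithms for verification of
polynomial identities. J. ACM 27 (1980), 701--717.

\bibitem{Seymour} P.D. Seymour: Decomposition of regular matroids. J. Combin. Theory Ser. B
28 (1980), 305--359.

\bibitem{Truemper} K. Truemper: Matroid Decomposition. Academic Press, 1992.

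\end{thebibliography}

\end{document}
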